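\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{The scaling limit and growth exponent for planar\\ Laplacian-$b$ random walk with $b$ near one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $b$ in an open interval containing $1$, the Laplacian-$b$ random walk on $\Z^2$ converges, in the sense of driving functions, to Schramm-Loewner evolution with some parameter $\kappa(b)$, and that its growth exponent is $1+\kappa(b)/8$. The case $b=1$ is loop-erased random walk. No martingale observable is known for the other values of $b$, and the proof uses a compactness argument across scales instead.
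\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $A$ be a finite subset of $\Z^2$, and let $H_A$ be the function that vanishes on $A$, is discrete harmonic elsewhere and grows like $\log|x|$. The Laplacian-$b$ random walk is a self-avoiding path $X$ started at the origin. Given $A=X[0,j]$, it steps to a neighbor $y$ of $X_j$ with $H_A(y)>0$, chosen with probability proportional to $H_A(y)^b$. Replacing $H_A$ by a Green's function gives a walk from the boundary of a domain to an interior point.

The model was introduced by Lyklema, Evertsz and Pietronero \cite{LEP} as a version of Laplacian growth in which only the tip grows. Lawler \cite{Law87} showed that $b=1$ gives loop-erased random walk (LERW), and this case is now well understood. Kenyon \cite{Ken} proved that the growth exponent of planar LERW is $5/4$. Lawler, Schramm and Werner \cite{LSW04} proved convergence to the Schramm-Loewner evolution $\SLE_2$ of \cite{Sch}. Masson \cite{Mas} derived the exponent from this convergence, for a large class of walks, and Lawler and Viklund \cite{LV} proved convergence in the natural parametrization.

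For other $b$, Hastings \cite{Has} predicted a continuous family of conformally invariant limits, and Lawler \cite{Law06} gave a heuristic argument for $\SLE_\kappa$ with $\kappa=6/(2b+1)$. A field theory has recently been proposed in \cite{PSW}. On the hexagonal lattice, $b=0$ is the percolation exploration path, to which Smirnov's theorem \cite{Smi} applies. On $\Z^2$ we know of no earlier proof of a scaling limit or of a growth exponent for any $b\ne1$. The difficulty is that the exact tools available for LERW (loop-erasure, spanning trees, martingale observables) are lost as soon as $b\neq1$.

Let $\Gr_b(n)$ be the expected number of steps that $X$ takes to leave the ball of radius $n$, and write $f(n)\approx g(n)$ if $\log f(n)/\log g(n)\to1$. We prove

\begin{thm}\label{main}
There exist $\eps>0$ and a function $\kappa:(1-\eps,1+\eps)\to(1,3)$, with $\kappa(b)\to\kappa(1)=2$ as $b\to1$, such that the following holds for $|b-1|<\eps$.
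\begin{enumerate}
\item The Loewner driving function of $n^{-1}X$ converges in law, locally uniformly, to that of whole-plane $\SLE_{\kappa(b)}$. For the walk in a bounded simply connected lattice domain, the driving function converges to that of radial $\SLE_{\kappa(b)}$ as the distance from the target to the boundary tends to infinity, uniformly over domains and starting points.
\item $\Gr_b(n)\approx n^{1+\kappa(b)/8}$.
\end{enumerate}
\end{thm}

Thus conformal invariance, and the equality of the growth exponent with the dimension of the limit, do not depend on the exact solvability of LERW. The proof does not compute $\kappa(b)$. It neither confirms Lawler's formula nor shows that $\kappa(b)\neq2$. We also do not address uniform convergence of the curves.

Several ideas are borrowed. Proving a uniform estimate from a blow-up and a Liouville theorem is a method from elliptic regularity \cite{AL,Sim}. Zhan \cite{Zha} studied the tip of SLE by growing the curve outward from the tip. The martingales of Section \ref{tipsec} come from \cite{LSW01}. The exponent is obtained by iterating an estimate at a fixed ratio of scales, as in \cite{Mas}.

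\subsection{Outline of the proof of Theorem \ref{main}}

Let $W$ be the driving function. Each step gives $W$ a drift of order $|b-1|$ times the harmonic measure of the tip. The absolute values of these drifts add up to a large quantity, so we must show that they cancel. The main estimate (Theorem \ref{drift}) is that over a stretch of $r$ lattice units, the mean of $W$ is at most $Mr^{-a}$ times its typical increment.

We first assume that the walk is close to $\SLE_2$ on every scale. If the estimate failed, we could divide the drift by its worst value and pass to a limit. Two facts make this possible. First, walks in nearby domains can be coupled so that they coincide exactly on the lattice (Theorem \ref{merge}). Second, the drift depends on the distant part of the domain essentially through one real parameter, and linearly (Proposition \ref{far}). The limit would be a nonzero ``local drift'' for $\SLE_2$ with the symmetries of the square lattice.

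We show that no such object exists (Theorem \ref{liouville}). Seen from the tip, a local drift can be expressed through the square of harmonic measure. The evolution of this square is governed by an operator whose spectrum can be computed, and the lattice symmetries remove every eigenvalue that could contribute.

Once the drift is small, the variance of $W$ per unit capacity on one scale is nearly an average of the same quantity on smaller scales. It therefore stays close to $2$, which justifies our assumption by continuity in $b$. A strong maximum principle then shows that it converges to a constant $\kappa(b)$.

\subsection{Structure of the paper}

Section \ref{prelim} contains definitions and known results. Section \ref{regsec} studies walks that are close to $\SLE_2$ on every scale. Section \ref{slesec} shows that local drifts vanish. In Section \ref{growthsec} we combine these results and prove Theorem \ref{main}.

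\section{Definitions and background}\label{prelim}

\subsection{Laplacian random walks}

A \emph{state} is a triple $s=(A,x,o)$. The obstacle $A$ is a connected subgraph of $\Z^2$, viewed as a closed subset of $\C$, and the tip $x$ is a vertex of degree one in $A$. The target $o$ is either a vertex in a bounded component of $\C\setminus A$, in which case $s$ is \emph{bounded}, or it is $\infty$, in which case $A$ is finite. Let $D$ be the component of the complement of $A$ in the sphere that contains $o$. Let $H$ be the Green's function with pole $o$ of simple random walk killed on $A$, with $H=H_A$ if $o=\infty$. A vertex is \emph{live} if $H>0$ there. We require that $x$ have a live neighbor.

A \emph{rule} is a function $b:\Z^2\to[1/2,3/2]$. The walk moves from $x$ to a live neighbor $y$ with probability proportional to $H(y)^{b(x)}$, and the edge $xy$ is added to $A$. We write $s_j$ for the state after $j$ steps. One step differs from a LERW step by $O(|b(x)-1|)$ in total variation.

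\subsection{A note about constants}

The positive constants $c$ and $C$ may differ at each occurrence. They are absolute unless other parameters have been fixed. We write $f\asymp g$ if $cg\le f\le Cg$. The numbers $\eta$ and $\eps$ will be required to be small at finitely many places.

\subsection{Charts and blocks}

Let $\psi$ map $D$ conformally onto the unit disc, with $\psi(o)=0$ and $\psi(x)=1$. The \emph{chart} of $s$ is the map $f(z)=\psi^{-1}(e^{iz})$ on the upper half-plane. We put
$$U(\rho)=U(s,\rho)=f(\{|z|<\rho,\ \Im z>0\}).$$
In the chart, the path is described by the radial Loewner equation $\partial_tg_t=\cot((g_t-W_t)/2)$ with $W_0=0$. For a stopping time $\tau$ of the walk, $t_\tau$ and $W_\tau$ are the capacity and the driving function after $\tau$ steps, and
$$m(s,\tau)=\E[W_\tau].$$

A \emph{block} is a pair $B=(s,\rho)$ whose \emph{radius} $\rho$ is at most a small absolute constant $\rho_0$. It ends at the first step $\tau_B$ after which $t\ge\rho^2$ or $\sup|W|\ge\rho$. Its \emph{size} is $r=\rho|f'(i\rho)|$. The \emph{$\ell$-children} of $B$ are the consecutive blocks of radius $\ell\rho$ along the path that start before $\tau_B$.

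The Koebe and Beurling estimates \cite{Law05,Pom} give the following for $r\ge1$. The path stays in $U(C\rho)$ up to $\tau_B$. One step has radius at most $C\rho r^{-1/2}$ in the current chart. If $s'$ is reached by time $\tau_B$, then $(s',\rho)$ has size comparable to $r$, and $(s',\ell\rho)$ has size at least $c\ell^2r$ for $\ell\le1$. A child may have larger size than its parent, since $D$ can have bottlenecks.

A state $\wt s$ \emph{agrees with $s$ to depth} $\Lambda\le1$ if it has the same tip, and $U(s,\Lambda)$ is a component of $\wt D\setminus f(\{|z|=\Lambda\})$ that does not contain $\wt o$. Then $\Phi=\wt f^{-1}\circ f$ extends by reflection to a univalent map on $\{|z|<\Lambda\}$ with $\Phi(0)=0$. We set
$$\alpha=\Phi''(0)/\Phi'(0),\qquad\text{so that }|\alpha|\le4/\Lambda .$$
Suppose that $\Lambda\ge C\rho$, $r\geq1$ and $\tau\le\tau_B$. Grow the same path in both states, and let $\Phi_\tau,\alpha_\tau$ refer to the new pair of states. The change of coordinates for Loewner's equation \cite[Section 4.6]{Law05} gives $d\wt t=\Phi_t'(0)^2dt$ and
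\begin{equation}\label{change}
\begin{gathered}
\wt W_\tau=\Phi'(0)\left[W_\tau+\alpha(\tfrac12W_\tau^2-3t_\tau)+O(\rho^3/\Lambda^2)\right],\\
\Phi_\tau'(0)=\Phi'(0)\left[1+\alpha W_\tau+O(\rho^2/\Lambda^2)\right],\qquad \alpha_\tau=\alpha+O(\rho/\Lambda^2).
\end{gathered}
\end{equation}

If $(s,\Lambda)$ is a block of large size, let $s^\pm(\Lambda)$ be obtained by moving the target to the vertex nearest $f(2\Lambda(\pm1+i))$. If $o=\infty$, we first add to $A$ a large square, joined to $A$ on the side opposite the tip. These two \emph{auxiliary states} are bounded, agree with $s$ to depth $\Lambda$, and have $\Phi'(0)\asymp\pm\alpha\asymp1/\Lambda$.

\subsection{Basic facts about harmonic functions}

\begin{lemma}[Boundary Harnack principle]\label{bhp}
Let $\rho\le c\Lambda$ and $\Lambda\le1$. Suppose that $h_1,h_2$ vanish on $A$, are positive at live vertices, and are discrete harmonic in $U(\Lambda)$. Then $h_1/h_2$ is constant on the live vertices of $U(\rho)$, up to a factor $1+O((\rho/\Lambda)^c)$. The same holds for half-discs about other real points.
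\end{lemma}

This is \cite[Lemma 3.7 and Corollary 3.8]{CW}. It is stated there for Euclidean annuli. The proof rests on \cite[Proposition 4.5 and Theorem 7.1]{Che} and uses only a lower bound on the discrete extremal length across the annulus. In our setting that bound follows by using $\log|f^{-1}|$ as a test function.

\begin{lemma}\label{approx}
There exists $a_0\in(0,1/10)$ such that for every block of size $r\ge1$, the following holds at the live vertices $f(z)\in U(\rho/2)$.
\begin{enumerate}
\item If $|h|\le H$ and $h$ is discrete harmonic in $U(\rho)$, then $h/H=h^*(z)/\Im z+O(r^{-a_0})$. Here $h^*$ is harmonic in the half-disc of radius $3\rho/4$, and $|h^*|\le C\Im z$.
\item If $\wt s$ agrees with $s$ to depth $\rho$, then $\wt H/H$ is a constant multiple of $\Im\Phi(z)/\Im z$, up to a factor $1+O(r^{-a_0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual estimate for ratios of Poisson kernels; compare \cite[Proposition 2.2]{LSW04} and \cite{KL}. By Koebe's theorem, points with $\Im z\ge\rho r^{-c}$ and $|z|\le\rho r^c$ are at distance at least $cr^{1/2}$ from $A$. There, discrete harmonic functions are approximated by continuous ones with an error that is a power of $r$. Nearer to $A$ they are small by Beurling's estimate. Thus $H\circ f$ is approximated by a positive harmonic function vanishing on the real line. This holds in the half-disc of radius $\rho r^c$ or, if that radius exceeds $1$, in a periodic strip of height $c\log r$. On $\{|z|<\rho\}$ such a function is proportional to $\Im z$, up to a power of $r$. Approximating $h$ and $\wt H$ in the same way gives both statements for $\Im z\ge\rho r^{-c'}$, with $c'$ small. The continuous ratios are Lipschitz up to the real line, so Lemma \ref{bhp} gives the rest.
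\end{proof}

From now on we fix $a=a_0/20$.

\subsection{Loop-erased random walk}

For $b\equiv1$, the walk is the loop-erasure of the Doob transform of simple random walk by $H$, which we call the conditioned walk. In a bounded state, its reversal is the loop-erasure of random walk from $o$ conditioned to hit $A$ at $x$. Changing the target multiplies the law of an initial segment by the ratio of the two Poisson kernels at its tip, normalized to be $1$ at time $0$.

\begin{thm}[Lawler, Schramm, Werner \cite{LSW04}]\label{lsw}
There is a decreasing function $\varpi(r)\to0$ with the following property. For LERW in a block of size $r\ge1$, given any initial part of the path, the expected increments of $W$ and $W^2-2t$ up to $\tau_B$ are at most $\varpi(r)\rho$ and $\varpi(r)\rho^2$ in absolute value.
\end{thm}

This is proved in \cite[Section 3]{LSW04} for finite $o$ and fixed $\rho$. The proof uses only the convergence of ratios of Poisson kernels, so by Lemma \ref{approx} it covers all blocks. We also use that the reversal of LERW from $o$ to $\infty$ converges as a curve to whole-plane $\SLE_2$ from $\infty$ to $o$; see \cite[Theorem 1.1]{LSW04} and \cite[Corollary 4.5]{Mas}.

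\subsection{Schramm-Loewner evolution}

Radial $\SLE_\kappa$ is driven by $\sqrt\kappa$ times a Brownian motion. For $\kappa\le4$ it is a simple curve that does not return to the boundary \cite{RS}. For a point $\zeta$ in the chart, put $\zeta_t=g_t(\zeta)-W_t$, with real part taken in $[-\pi,\pi]$, and $\Upsilon_t(\zeta)=\Im\zeta_t/|g_t'(\zeta)|$. The latter decreases in $t$.

\begin{thm}\label{onepoint}
Let $1\le\kappa\le3$ and fix $C_0$.
\begin{enumerate}
\item The curve comes within $\delta|\sin(\theta/2)|$ of a real point $\theta$ with probability at most $C\delta^{8/\kappa-1}$.
\item If $\Im\zeta\le C_0$, the probability that $\Upsilon_t(\zeta)$ ever decreases by a factor $e^{-K}$ is at most $Ce^{-(1-\kappa/8)K}$.
\item If also $|\Re\zeta|\le C_0\Im\zeta$ and $K$ is large, then with probability at least $ce^{-(1-\kappa/8)K}$ this happens at a time $t<C(\Im\zeta)^2$ at which $|\Re\zeta_t|<\Im\zeta_t$.
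\end{enumerate}
\end{thm}

The upper bounds are in \cite{MZ}. The lower bound is the one-point estimate of \cite{Bef} (see also \cite[Section 7.4]{Law05}), together with the local equivalence of radial and chordal SLE.

\section{Some results for regular rules}\label{regsec}

A rule is \emph{$\eta$-regular} if $|b(x)-1|\le\eta$ for all $x$, and for all blocks of size $r\ge1$,
\begin{equation}\label{regular}
|\E W_{\tau_B}|\le(\eta+\varpi(r))\rho,\qquad|\E[W_{\tau_B}^2-2t_{\tau_B}]|\le(\eta+\varpi(r))\rho^2 .
\end{equation}
Apart from Lemma \ref{small}, this section concerns $\eta$-regular rules with $\eta$ small. For large $r$, (\ref{regular}) implies that
$$w(B):=\E t_{\tau_B}\asymp\rho^2 .$$
Hence, if $\ell^2r$ is large, the number of $\ell$-children has all $L^p$ norms $O(\ell^{-2})$. By the martingale central limit theorem applied along children, $\rho^{-1}W_{\rho^2t}$ converges to $\sqrt2$ times Brownian motion as $\eta\to0$ and $r\to\infty$.

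\subsection{Blocks of bounded size}

A block of bounded size can contain arbitrarily many steps. The next lemma shows that this matters only at its very beginning.

\begin{lemma}\label{small}
Fix $r_0$ and $\ell<1<L$, and let $(s,\rho)$ have size at most $r_0$, with $L\rho\le1$. There is a stopping time $\sigma$, up to which the path stays in $U(\ell\rho)$, such that the following holds.
\begin{enumerate}
\item With probability at least $1-CR^{-c}$, every vertex of $U(L\rho)$ ever visited by LERW from $s_\sigma$ can be joined to $X_\sigma$ in $D_\sigma$ within distance $R$ of $X_\sigma$.
\item For $p>0$ there exist $K,\eps$ such that, for any rule with $|b(\cdot)-1|\le\eps$, the walk from $s_\sigma$ can be coupled with LERW so that with probability $1-p$ they agree until they leave $U(L\rho)$, and do so within $K$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Corollary 4.18]{Pom} there are crosscuts $\Gamma_1\subset U(\ell\rho)$ and $\Gamma_2\subset U(2L\rho)$ of bounded diameter that separate the tip and $U(L\rho)$, respectively, from the target. They are joined by a path of bounded diameter. Let $\sigma$ be the first time at which an edge at the tip meets $\Gamma_1$. We work in the state $s_\sigma$.

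Two live vertices that are joined in $D$ by a path inside a square are also joined by a lattice path in the square enlarged by $2$. Otherwise a chain of adjacent or diagonally adjacent vertices of $A$ separates them in the larger square. Any link of this chain that meets $D$ is a crosscut with all live vertices on one side. The given path then crosses the chain an even number of times, a contradiction.

Let $H_*$ be the maximum of $H$ over the endpoints of edges that meet $\Gamma_2$. By the previous paragraph and Harnack's inequality, $H\ge cH_*$ at the live neighbors of the tip. From a vertex of $U(L\rho)$ that is not joined to the tip within distance $R$, random walk must cross an annulus of ratio $cR$ to reach $\Gamma_2$. Beurling's estimate gives $H\le CR^{-c}H_*$ at such vertices. The conditioned walk therefore visits them with probability at most $CR^{-c}$, which proves 1. Part 2 follows because a self-avoiding path takes $O(R^2)$ steps in a disc of radius $R$.
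\end{proof}

\subsection{Passing to smaller scales}

Fix $R\ge1$ and a large $K$. For a block of size $r>KR$, put $\ell(B)=(R/r)^{a/4}$. Weight each $\ell(B)$-child $B'$ of $B$ by $w(B')$ and take expectations. This gives a measure on blocks of total mass $w(B)(1+O(\ell(B)^2))$. After normalization it defines a Markov chain $B=B_0,B_1,\dots$, which we stop at the first block $B_I$ of size at most $KR$.

\begin{lemma}\label{chain}
If $K$ is large and $\eta$ is small, then $B_I$ has size in $[R,KR]$, and
$$\E\sum_{i<I}\ell(B_i)\le4K^{-a/4}.$$
Moreover, for any fixed $C$, $\E\exp(C\sum_{i<I}\ell(B_i))\le2$ once $K$ is large enough.
\end{lemma}

\begin{proof}
A child has size at least $c\ell(B)^2r\ge R$. We claim that the size of $B_1$, divided by $r$, tends to $0$ in probability as $K\to\infty$ and $\eta\to0$.

Scale so that $\rho=1$, and put $h_t(z)=g_t^{-1}(z+W_t)$ and $q_t(y)=y|h_t'(iy)|$. The image under $h_t$ of the disc of radius $y/2$ about $iy$ has area comparable to $q_t(y)^2$, and $-\partial_t\Upsilon_t\asymp q_t(y)/y^2$ on it. Integrating over space and over the duration of the block gives
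$$\int q_t(y)^3\,dt\le Cy^2 .$$
Summing over dyadic scales, $\int|h_t(i\ell)-h_t(iy)|\,dt\le Cy^{2/3}$ for $\ell<y$. For fixed $y$, $h_t(iy)$ converges in law to its value for $\SLE_2$, and that curve avoids the real line. So for most $t$, $\Im h_t(i\ell)$ is bounded below in probability, while $q_t(\ell)\to0$. The child in progress at time $t$ has size comparable to $q_t(\ell)|f'(h_t(i\ell))|$, and the claim follows.

Let $V(B)=\min\{\ell(B),4K^{-a/4}\}$. By the claim, $\E[V(B_{i+1})\mid B_i]\ge2V(B_i)$ for $i<I$, which gives the first bound. The sizes along the chain are bounded, so $I<\infty$. The exponential bound follows by expanding the exponential and using the Markov property, as in Khasminskii's lemma.
\end{proof}

\subsection{Changing the state far from the tip}

Let $\omega(s,\rho)\le2$ be the largest oscillation of $h/H$ over the live neighbors of the tip, among functions $h$ with $|h|\le H$ that are discrete harmonic in $U(s,\rho)$.

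\begin{lemma}\label{squares}
For every block, $\E\sum_{j<\tau_B}\omega(s_j,\rho)^2\le C$.
\end{lemma}

\begin{proof}
Truncate the sum after $n$ steps. Let $Q\le4n$ be the supremum of its expectation over all blocks, and let $Q'$ be the supremum over blocks of size at most $K$. We first show that $Q\le CQ'$ for a large fixed $K$.

For $u=h/H$, with $h$ as above, set
$$\|u\|_\rho=\inf_{\lambda_0,\lambda}\Big\{|\lambda|+C_0\rho^{-1}\sup_{U(\rho)}|u-\lambda_0-\lambda\Re z|\Big\}.$$
By Lemma \ref{approx}, $u-\lambda_0-\lambda\Re z$ is a harmonic function divided by $\Im z$, up to an error $Cr^{-a_0}\rho\|u\|_\rho$. If $C_0$ is large, Taylor's theorem therefore gives
$$\|u\|_{\ell\rho}\le(1+C\ell+Cr^{-a_0}/\ell)\|u\|_\rho .$$
Use the chain with $R=1$, so that $r^{-a_0}/\ell\le\ell$. If step $j$ belongs to the nested blocks $B_0,\dots,B_I$, of radii $\rho=\rho_{(0)},\dots,\rho_{(I)}$, then
$$\omega(s_j,\rho)\le C\frac{\rho_{(I)}}{\rho}\prod_{i<I}(1+C\ell(B_i))\;\omega(s_j,\rho_{(I)}).$$
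Square and sum over $j$. Since $w(B_I)\asymp\rho_{(I)}^2$, Lemma \ref{chain} gives $Q\le CQ'$.

Now take a block of size at most $K$, and apply Lemma \ref{small} with $p=1/2$ and a large constant $L$. Before $\sigma$, Lemma \ref{bhp} gives $\omega(s_j,\rho)\le C\ell^c\omega(s_j,C\ell\rho)$, so these steps contribute at most $C\ell^{2c}Q$. With probability at least $1/2$ the block ends within $K'=K'(\ell)$ further steps. Otherwise we start again. Hence $Q'\le2(C\ell^{2c}Q+4K')$. For small $\ell$ this bounds $Q$ independently of $n$.
\end{proof}

\begin{lemma}\label{girsanov}
Let $B$ have large size $r$, and put $\Lambda_*=\min\{\rho_0,\rho r^{a_0/2}\}$. There is a martingale $N$, stopped at $\tau_B$, with $\|\sup|N|\|_4\le C\rho$ and the following property. If $\wt s$ agrees with $s$ to depth $\Lambda\in[C_1\rho,\Lambda_*]$, then the likelihood ratio $Z$ of the walk from $\wt s$ with respect to the walk from $s$ satisfies
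$$\Big\|\sup_{j\le\tau_B}|Z_j-1-\alpha N_j|\Big\|_2\le C\rho^2/\Lambda^2 .$$
Here $C_1$ is a large absolute constant.
\end{lemma}

\begin{proof}
By Lemma \ref{approx} and (\ref{change}), a constant multiple $u_j$ of $\wt H_j/H_j$ equals $1+\alpha\Re z+O(\rho^2/\Lambda^2)$ on $U(s_j,2\rho)$. Let $u_j^+,\alpha^+$ belong to $s^+(\Lambda_*)$, and put $y_j=(u_j^+-1)/\alpha^+$. Then
$$u_j=1+\alpha y_j+e_j,\qquad|y_j|\le C\rho,\qquad|e_j|\le C\rho^2/\Lambda^2 ,$$
and $H_jy_j$ and $H_je_j$ are discrete harmonic. Write $\omega_j=\omega(s_j,\rho)$. The oscillations of $y_j$ and $e_j$ over the possible next steps are at most $C\rho\omega_j$ and $C\rho^2\omega_j/\Lambda^2$.

Let $\Delta N_j$ be $b(X_j)y_j(X_{j+1})$ minus its conditional mean. The factor $Z_{j+1}/Z_j$ is $u_j(X_{j+1})^{b(X_j)}$ divided by its conditional mean. Hence
$$Z_{j+1}/Z_j=1+\alpha\Delta N_j+O(\rho^2\omega_j/\Lambda^2),$$
and the last term has conditional mean zero. From any time in $B$, the rest of $B$ is covered by blocks of radius $\rho$ whose number has bounded mean. So Lemma \ref{squares} also holds conditionally, and $\sum\omega_j^2$ has a bounded exponential moment. For large $C_1$ it follows that $Z$ is bounded in $L^8$. Burkholder's inequality, applied to $Z-1$ and then to $Z-1-\alpha N$, finishes the proof.
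\end{proof}

\begin{cor}\label{transfer}
Fix $T,d>0$. Stop the walk before $t$ exceeds $T\rho^2$, before the depth of agreement falls below $d\rho$, and before $\int\alpha_t^2dt$ exceeds $\delta\le1$. Then $\E Z^2\le e^{C\delta}+o(1)$ as $r\to\infty$.
\end{cor}

\begin{proof}
Over a block of radius $\ell\rho$, the second moment of $Z$ is multiplied by at most $1+C(\alpha^2\ell^2\rho^2+\ell^4/d^4)$, while $t$ gains at least $c\ell^2\rho^2$ on average. For small $\ell$ and large $C$,
$$Z^2\exp\Big(-C\int\alpha_t^2dt-C\ell^2t/(d^4\rho^2)\Big)$$
is therefore a supermartingale along consecutive blocks. Let $r\to\infty$ and then $\ell\to0$.
\end{proof}

In the next proposition, the error is proportional to the bound on the drift. This is what will allow us to divide by that bound.

\begin{prop}\label{far}
Let $\epsilon(r)=M(r^{-a}+\delta)$ with $M\ge1$ and $\delta\ge0$. Suppose that $|m(s,\tau)|\le\rho\,\epsilon(r)$ for all blocks of size $r\ge1$ and all $\tau\le\tau_B$. Then for each block of large size and each $\tau\le\tau_B$ there is a number $\mu$, with $|\mu|\le C\rho^2\epsilon(r)$, such that
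$$\left|\frac{m(\wt s,\tau)}{\Phi'(0)}-m(s,\tau)-\alpha\mu\right|\le C\epsilon(r)\frac{\rho^3}{\Lambda^2}$$
whenever $\wt s$ agrees with $s$ to depth $\Lambda$ and $C_1\rho\le\Lambda\le\Lambda_0:=\min\{\rho_0,\rho r^{a_0/5}\}$. The constant $C$ does not depend on $M$ or $\delta$.
\end{prop}

\begin{proof}
Fix a small $\ell$, and consider the generations of $\ell$-children for which $\ell^i\ge r^{-a_0/5}$. Write $\varrho_i=\ell^i\rho$. The drift in generation $i$ is at most $\varrho_i\epsilon_i$, where $\epsilon_i=C\ell^{-2ai}\epsilon(r)$. Let $R_i$ be the best constant such that every block and stopping time in generation $i$ admits a slope $\mu$ with error at most $R_i\varrho_i^3/\Lambda^2$ for $C_1\varrho_i\le\Lambda\le\Lambda_0$. Lemma \ref{girsanov} applies throughout this range, and with (\ref{change}) it gives $R_i\le C$. Testing against $s^+(\varrho_{i-1})$ shows that, for $i\ge1$,
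\begin{equation}\label{slope}
|\mu|\le C\varrho_i^2(\epsilon_i/\ell+\ell R_i).
\end{equation}

Take a block in generation $i$ and normalize $\Phi'(0)=1$. Index its children by $k$, stopping each at $\tau$ if necessary. Let $m_k,\mu_k$ be their drifts and slopes, and evaluate all other quantities at their starting times. By the Markov property,
$$m(\wt s,\tau)=\E\sum_kZ_k\Phi_k'(0)\left[m_k+\alpha_k\mu_k+O(R_{i+1}\varrho_{i+1}^3/\Lambda^2)\right].$$
By Lemma \ref{girsanov} and (\ref{change}), $Z_k\Phi_k'(0)=1+\alpha(N_k+W_k)+O(\varrho_i^2/\Lambda^2)$, with the supremum of the error measured in $L^2$. Also $\alpha_k=\alpha+O(\varrho_i/\Lambda^2)$. Choose
$$\mu=\E\sum_k\left[(N_k+W_k)m_k+\mu_k\right],$$
which does not depend on $\wt s$. The number of children is $O(\ell^{-2})$ in $L^2$, so (\ref{slope}) gives
$$R_i\le C\epsilon_{i+1}/\ell+C\ell R_{i+1}.$$
Choose $\ell$ with $C\ell\le\ell^{1/2}$ and iterate. This gives $R_0\le C\epsilon(r)+Cr^{-a_0/10}\le C\epsilon(r)$. The bound on $\mu$ follows by testing against $s^+(C_1\rho)$.
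\end{proof}

\subsection{The merging lemma}

Two blocks $(s,\rho)$ and $(\wt s,\wt\rho)$ in bounded states are \emph{$\zeta$-close} if
$$|f(\rho z)-\wt f(\wt\rho z)|\le\zeta r\qquad\text{for }|z|\le1/\zeta,\ \Im z\ge\zeta .$$
Two paths started from them are \emph{$\xi$-merged} if they share a lattice segment that covers the capacity interval $[\xi\rho^2,\rho^2]$ of the first and $[\xi\wt\rho^2,\wt\rho^2]$ of the second.

\begin{thm}[Merging Lemma]\label{merge}
For every $\xi>0$ there exist $\zeta,\eta,r_0$ such that, under any $\eta$-regular rule, the walks from two $\zeta$-close blocks of size at least $r_0$ can be coupled to be $\xi$-merged with probability at least $1-\xi$.
\end{thm}

Such a coupling need not be Markovian, so we use it as follows. For $\sqrt\xi\ll\lambda\le1/100$, we \emph{stop at radius $\lambda\rho$}. That is, we stop each walk when it first meets $f(\{|z|=\lambda\rho,\ \Im z\ge\sqrt\zeta\rho\})$, or at the end of its block, and discard the rest. Since $\SLE_2$ is simple and avoids the real line, the stopped states have, with high probability, the same tip, and they agree to a depth that is at least a fixed fraction of $\rho$.

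\begin{proof}
\emph{Step 1: LERW.} The theorem holds for LERW. Indeed, by Lemma \ref{approx} we may move both targets to one vertex at a small cost in total variation. We use $o$ if $L\rho\ge1$ and a vertex near $f(iL\rho)$ otherwise, where $1\ll L\ll1/\zeta$. Start random walks at this vertex, conditioned to hit the two obstacles at their tips. As $\zeta\to0$ and $r\to\infty$, the ratio of the two conditioning functions tends to a constant away from the boundaries. The walks can thus be coupled to agree until they are within $\lambda'\rho$ of the tips in the charts. If $\lambda'\ll\lambda$, they then stay within $\lambda\rho$ with high probability. Their loop-erasures agree until they first come that close. Reversing them proves the claim.

\emph{Step 2: the induction.} Let $P(\xi,\zeta,r)$ be the conclusion of the theorem for pairs of size $r$. We will find an absolute $\xi_0$ and a function $\zeta(\xi)$ with the following property.
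\begin{quote}
$(*)$ Given $\xi,\zeta_0,r_0$, if $\eta$ is small and $r$ is large, then $P(\xi_0,\zeta_0,r')$ for all $r'\in[r_0,r/2]$ implies $P(\xi,\zeta(\xi),r)$.
\end{quote}
This suffices. Choose $\zeta_0\le\zeta(\xi_0)$ and $r_0$ so that Step 1 holds with parameters $\xi_0/2$, $2\zeta_0$ and $r_0/2$. By Lemma \ref{small}, $P(\xi_0,\zeta_0,r)$ holds on any fixed range $[r_0,r_1]$ once $\eta$ is small. By $(*)$ and induction it holds for all $r\ge r_0$. One more application of $(*)$ gives every $\xi$.

\emph{Step 3: one attempt.} Fix $\lambda$. We take limits in the following order: $\eta\to0$ and $r\to\infty$, then $\ell\to0$, then $\zeta\to0$ and $K\to\infty$. An attempt has three stages.
\begin{enumerate}
\item[(i)] Couple the walks so that their driving functions have the same joint limit as those of the LERWs in Step 1, and stop at radius $\lambda\rho$. With high probability the limiting states agree to a positive depth. The actual states then carry $\zeta_0$-close blocks, the first of radius $\ell\rho$, with size in $[r_0,r/2]$.
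\item[(ii)] Couple the walks from these blocks by the hypothesis in $(*)$, and stop at radius $\ell\rho/100$. If $\xi_0$ is small, then with probability at least $0.9$ the two new pieces coincide, apart from initial parts of radius $C\sqrt{\xi_0}\,\ell\rho$.
\item[(iii)] On this event, couple the continuations maximally up to radius $K\ell\rho$. If they agree, couple them maximally again up to capacity $2\rho^2$.
\end{enumerate}
To estimate the failure probabilities in (iii), first continue both paths by LERW. Move the targets to a common vertex as in Step 1. The total variation distance is then at most the probability that one of the conditioned walks meets the obstacle of the other. In the limit this can happen in two ways. The walk may return to radius $C\sqrt{\xi_0}\,\ell\rho$ from radius $\ell\rho/100$ or $K\ell\rho$. By scaling and the transience of Brownian excursions, these probabilities tend to $0$ as $\xi_0\to0$ and as $K\to\infty$, respectively, uniformly in small $\ell$. Or it may visit the set where the limiting states of (i) differ, and this probability tends to $0$ with $\zeta$.

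The same bounds hold for the two limiting $\SLE_2$ laws. By (\ref{change}), these differ by a drift $2\alpha_t$ in the driving function. By Girsanov's theorem, a small total variation distance forces $\int\alpha_t^2dt$ to be small in probability. Corollary \ref{transfer} now transfers the bounds to our rule. We conclude, for a suitable absolute $\xi_0$, that the attempt fails in (ii) or in the first part of (iii) with probability at most $1/2$, and fails in any other way with probability $o(1)$.

\emph{Step 4: repeated attempts.} After a failure of the first kind, both paths have radius $O(\lambda\rho)$. The resulting blocks are $\zeta'$-close, where $\zeta'\to0$ as $\lambda,\zeta\to0$, and we may try again. Make $k$ attempts with $\zeta\ll\lambda_1\ll\dots\ll\lambda_k\ll\sqrt\xi$. The probability of not merging is at most $2^{-k}+o(1)$. Only $\ell$, $\eta$ and $r$ depend on $\zeta_0$ and $r_0$, so this proves $(*)$.
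\end{proof}

\section{Some results for $\SLE_2$}\label{slesec}

\subsection{The past seen from the tip}\label{tipsec}

Let $\beta$ be a simple curve from $0$ to $\infty$, and let $\beta_v$ be its initial piece of logarithmic capacity $e^v$. Let $G_v$ map the exterior of the unit disc onto the complement of $\beta_v$, so that $G_v(w)=e^vw+O(e^v)$ uniformly. We call $z\mapsto G_v(e^{-iz})$ \emph{chart $v$}. Let $\theta_v$ and $\phi_v$ be the positions of $0$ and of the other end of $\beta_v$ in this chart. Put $\Theta_v=\theta_v-\phi_v\in(0,2\pi)$ and $S_v=\sin(\Theta_v/2)$. Let $p_{v,u}$ be the derivative at $\theta_v$ of the map from chart $v$ to chart $u$. Let $d_v\le CS_v$ be the distance in chart $v$ from $\theta_v$ to the rest of $\beta$.

If $\beta_v$ is continued by radial $\SLE_2$ to $\infty$, then $\phi$ is $\sqrt2$ times a Brownian motion, and
$$d\theta_u=\cot(\Theta_u/2)\,du,\qquad d\log p_{v,u}=-du/(2S_u^2).$$
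Conditionally on $\beta_v$, and for $u\ge v+1$, we have
\begin{equation}\label{moments}
\begin{gathered}
p_{v,u}\le e^{-(u-v)/2},\qquad\E[p_{v,u}S_u^{-2}]\le CS_ve^{-3(u-v)/4},\\
\E[S_u^{-2}]\le C,\qquad\E[d_v^{-2}]\le CS_v^{-2}.
\end{gathered}
\end{equation}
Indeed, $e^{3u/4}p_{v,u}S_u$ is a martingale. The process $\Theta$ is a radial Bessel process whose density after unit time is $O(S^2)$, and $O(S^4)$ after weighting by this martingale. The last bound follows from Theorem \ref{onepoint}.

Now let $\gamma$ be whole-plane $\SLE_2$ from $\infty$ to $o$. Fix $h>0$, and let $\mathcal G$ be a uniformly shifted copy of $h\Z^2$. A \emph{mark} is a time at which, for some $w\in\mathcal G$, $\gamma$ hits the disc $D(w,h)$ for the first time since it was last outside $D(w,4h)$. Between consecutive marks, $\gamma$ moves by at most $10h$. Whether a time is a mark, and the rule for the next mark, depend only on $\mathcal G$ and on the part of $\gamma$ since it was last at distance $10h$ from its current position.

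Given a mark $t$, put $z=\gamma(t)$, and let $\beta$ be the reversal of $\gamma(-\infty,t]-z$. Let $\Phi_v$ be the map from chart $v$ to the chart of $\C\setminus\beta$ with target $y=o-z$. Its derivatives are evaluated at $\theta_v$. Put $v_0=\log(100h)$.

\begin{lemma}\label{palm}
There is a measure $\nu$ on pairs $(\beta_{v_0},\mathcal G-z)$, invariant under the symmetries of the square, with $\int S_{v_0}d\nu\le C$, such that
$$\E\sum_{\text{marks}}F=h^{-2}\int_\C dz\int d\nu\;\E[F\,\Phi_{v_0}']$$
for every $F=F(z,\beta,\mathcal G)\ge0$ supported on $|z-o|\ge1000h$. On the right, $dz$ is area and $\beta_{v_0}$ is continued by radial $\SLE_2$ to $\infty$.
\end{lemma}

\begin{proof}
On a fine lattice, replace $\gamma$ by the branch of the uniform spanning tree between $\infty$ and $o$. Use Wilson's algorithm \cite{Wil}, starting from $z$. The probability that the branch contains the path $z+\beta$ is the probability that LERW from $z$ to $\infty$ equals this path, times the probability that random walk from $o$ first hits it at $z$.

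Write the last factor as the harmonic measure from $\infty$ of $0$ in $\beta_{v_0}$, times a ratio. The ratio is bounded, by monotonicity and Harnack's inequality. It converges to $\Phi'_{v_0}$, by Lemma \ref{approx} and the convergence of Green's functions. Given $\beta_{v_0}$, the rest of the LERW converges to radial $\SLE_2$ by Theorem \ref{lsw}. The remaining factors, including the indicator of a mark, depend only on $(\beta_{v_0},\mathcal G-z)$, and they have the symmetries of the square. The left side of the discrete identity converges, and the conditional mean of the ratio has a positive limit. Hence these factors converge vaguely, after normalization, to a measure $h^{-2}\nu$.

By scaling, $\int S_{v_0}d\nu$ does not depend on $h$. When $1000h\le|z-o|\le2000h$, the martingale above gives $\E\Phi'_{v_0}\ge cS_{v_0}$. The expected number of marks in this region is finite, by the bounds on annulus crossings in \cite{ABNW}. Thus the integral is finite.
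\end{proof}

\subsection{A spectral gap}

For bounded $V(\theta,\phi)$ put $TV(\theta,\phi)=\E^{\theta,\phi}[p_{0,1}^2V(\theta_1,\phi_1)]$. A rotation adds the same constant to both variables. Let $\mathcal X$ be the space of bounded $V$ that are invariant under rotation by $\pi/2$, and whose average over all rotations is odd under $(\theta,\phi)\mapsto(-\theta,-\phi)$.

\begin{lemma}\label{gap}
For bounded $V$, $|\partial_\theta TV|\le C\|V\|_\infty/S$. For $V\in\mathcal X$, $\|T^nV\|_\infty\le Ce^{-5n/2}\|V\|_\infty$.
\end{lemma}

\begin{proof}
The operator $T$ is the time one map of the semigroup with generator
$$\partial_\phi^2+\cot(\Theta/2)\,\partial_\theta-S^{-2}.$$
The associated parabolic operator satisfies H\"ormander's condition \cite{Hor}. Near the diagonal it does so uniformly, after scaling space by $S$ and time by $S^2$. Interior estimates give $|\nabla TV|\le C\|V\|_\infty/S$. Also $|TV|\le CS\|V\|_\infty$ by (\ref{moments}). Hence $T$ is compact. It preserves $\mathcal X$ and commutes with rotations. So it suffices to show that $\Re E>5/2$ whenever $e^{ik\theta}\psi(\Theta)\in\mathcal X$ is an eigenfunction of the generator with eigenvalue $-E$.

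Let $q=(\sqrt{17}-1)/2$, so that $q(q+1)=4$, and write $\psi=S^qu$. Then
$$u''+\cot(\Theta/2)\left[(q+1)u'+iku\right]=\left[q(q+2)/4-E\right]u .$$
The exponents at $0$ and at $2\pi$ are $0$ and $-1-2q$. As $\psi$ is bounded, $u$ is analytic at both points. The solution analytic at $0$ is unique up to a constant, so $u(\Theta+2\pi)$ is a multiple of $u(\Theta)$, and $u$ is entire. In the variable $e^{i\Theta}$, the points $0$ and $\infty$ are regular singular points. Therefore $u=e^{i\lambda\Theta}P(e^{i\Theta})$ for a polynomial $P$ of some degree $n$, with $P(0)\ne0$. Letting $\Theta\to\pm i\infty$ gives
$$-\lambda^2+(q+1)\lambda+k=q(q+2)/4-E=-(\lambda+n)^2-(q+1)(\lambda+n)-k .$$
With $N=q+1+n$, we obtain $\lambda=-k/N-n/2$ and
$$E=\frac{k^2}{N^2}+\frac{N^2-1}4 .$$
If $k\ne0$, then $|k|\ge4$ and $E\ge|k|-1/4>5/2$. If $k=0$, then $\psi$ is odd, so $n\ge1$. Then $N>7/2$, and again $E>5/2$.
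\end{proof}

\subsection{Local drifts vanish}

A \emph{continuum state} $\sigma$ is a conformal map from the unit disc into $\C$, with the topology of locally uniform convergence. Blocks and agreement are defined as before, with radial $\SLE_2$ in place of the walk. In a \emph{slit state}, the domain is the complement of a simple curve from the tip to $\infty$.

A \emph{drift} is a continuous function $\chi(\sigma,t)$ such that
$$\chi(\sigma,t+t')=\chi(\sigma,t)+\E\chi(\sigma_t,t').$$
For a stopping time $\tau\le t$, put $m(\sigma,\tau)=\chi(\sigma,t)-\E\chi(\sigma_\tau,t-\tau)$. This does not depend on $t$. It is additive over consecutive stopping times, and continuous in $\tau$. The drift is \emph{local} if the following holds for all blocks and all $\tau\le\tau_B$.
\begin{enumerate}
\item[(L1)] $|m(\sigma,\tau)|\le C\rho(1+r^{-a})$.
\item[(L2)] For slit states, the conclusion of Proposition \ref{far} holds with $\epsilon(r)=1+r^{-a}$, for all depths $\Lambda\ge C\rho$.
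\item[(L3)] There is a fixed circle or line $\Gamma$, possibly degenerate or empty, with this property. Let $\sigma$ be a slit state, and suppose that the curve stays in a closed disc $\Delta$ up to $\tau$. Let $\iota$ be a symmetry of the square composed with a translation. If $\Delta$ and $\iota\Delta$ lie in the same component of $\C\setminus\Gamma$, then $m(\iota\sigma,\tau)=\pm m(\sigma,\tau)$, with the minus sign when $\iota$ reverses orientation.
\end{enumerate}

\begin{thm}\label{liouville}
Every local drift is zero.
\end{thm}

\begin{proof}
\emph{Step 1: test functions.} Fix $o$, and let $\sigma_t$ be the states of the whole-plane curve $\gamma$. Let $R_1<R_2<R_3$ and $D(w,R_0)\subset D(o,R_2)$. Let $\tau_0$ be the hitting time of $D(w,R_0)$. Let $\tau_1$ be the first time at which $\gamma$ hits $D(o,R_1)$ or, having hit $D(o,R_2)$, leaves $D(o,R_3)$. Let $\psi$ be a finite product of functions $\min\{1,\dist(w_i,\gamma(-\infty,\tau_0])\}$. Let $Y_t$ be the average of $\psi\,1\{\tau_0\le t<\tau_1\}$ over the four radii, with smooth compactly supported densities.

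Each factor is monotone in the radii. Moving the curve by $\delta$ has no more effect than changing the radii by $\delta$ and $\psi$ by $C\delta$. So $Y_t$ is a Lipschitz function of $\gamma(-\infty,t]$ in the uniform distance. It vanishes unless $|\gamma(t)-o|\le C$ and the curve is at distance at least $c$ from $o$. For a mark $t$, let $m$ be the drift from $\sigma_t$ until the next mark. We will show that
\begin{equation}\label{goal}
I(h):=\E\sum_{\text{marks }t}Y_t\,m\longrightarrow0\qquad\text{as }h\to0 .
\end{equation}

This implies the theorem. By Beurling's estimate, the curve up to the next mark lies in a block of radius $Ch^{1/2}$ and size at least $ch$. Thus $|m|\le Ch^{1/2-a}$. By additivity, $I(h)$ converges to the average of $\E[\psi\,1\{\tau_0<\tau_1\}\,m(\sigma_{\tau_0},\tau_1-\tau_0)]$. The functions $\psi$ determine the curve up to $\tau_0$. So for almost all radii, the drift from $\tau_0$ to $\tau_1$ vanishes almost surely. Hitting times of a countable family of discs are dense. Using continuity and additivity, and letting $R_1\to0$ and $R_2,R_3\to\infty$, we get $\chi(\sigma_t,\cdot)=0$ almost surely. Slit maps are dense and Brownian motion has full support, so $\chi\equiv0$.

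\emph{Step 2: symmetrization.} Apply Lemma \ref{palm}, and write $p_v=p_{v_0,v}$. Let $v$ range over $v_0,v_0+1,\dots,v_1$, where $e^{v_1}$ is comparable to a small constant. On the support of $Y$, monotonicity of the Green's function gives
\begin{equation}\label{mono}
\Phi_v'\le Cp_{v,v_1},\qquad|\Phi_v''|\le C\Phi_v'/d_v .
\end{equation}
By (\ref{moments}), the tips $z$ within $20h$ of $\Gamma$ contribute at most $Ch^{-2}\cdot h\cdot h^{3/4}\cdot h^{1/2-a}=o(1)$.

Consider the remaining tips in one component of $\C\setminus\Gamma$. By (L3), $m$ is given there by a function of $(\beta,\mathcal G-z,y)$ that is invariant under quarter turns and odd under reflections. The measure in Lemma \ref{palm} is invariant under these maps. We may therefore replace $Y$, multiplied by the indicator of these tips, by its signed average $\overline Y(\beta,y)$ over the symmetries of the square. This function is still bounded, and Lipschitz in $\beta$.

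\emph{Step 3: linearization.} In chart $v$, the curve up to the next mark stays within $\rho_v=C(he^{-v})^{1/2}$ of $\theta_v$. Blocks of this radius have size at least $ch$. Suppose that $S_v\ge C\rho_v$. Form two test states by continuing $\beta_v$ along the geodesic to $\infty$ and placing the target at $\theta_v+(\pm1+i)S_v/10$. Applying (L1) and (L2) to one of them gives numbers $m_v,\mu_v$, determined by $\beta_v$ and the grid, such that
\begin{equation}\label{lin}
|m_v|\le Ch^{-a}\rho_v,\quad|\mu_v|\le Ch^{-a}\rho_v^2,\quad|m-\Phi'm_v-\Phi''\mu_v|\le Ch^{-a}\Phi'\rho_v^3/\Lambda^2 .
\end{equation}
The last bound holds for every slit state that agrees with chart $v$ around $\theta_v$ to a depth $\Lambda\in[C\rho_v,S_v]$, where $\Phi$ is the change of chart. If $S_v<C\rho_v$, put $m_v=\mu_v=0$. We may assume that this is the case for $v\le v_0+2$.

Let $\Psi_v=(\Phi_v')^2$. By (\ref{lin}), the integrand $\Phi'_{v_0}m=p_v\Phi_v'm$ is approximated by
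$$F_v=p_v\left(m_v\Psi_v+\tfrac12\mu_v\Psi_v'\right).$$
Let $g$ be the map from chart $v-1$ to chart $v$. The chain rule gives
$$F_v-F_{v-1}=p_v\left(\hat m_v\Psi_v+\tfrac12\hat\mu_v\Psi_v'\right),$$
where $\hat m_v=m_v-g'm_{v-1}-g''\mu_{v-1}$ and $\hat\mu_v=\mu_v-(g')^2\mu_{v-1}$. With $d=\min\{d_{v-1},S_v\}$,
$$|\hat m_v|+|\hat\mu_v|/S_v\le Ch^{-a}\rho_v^3/d^2 .$$
If $d\ge C\rho_v$, this follows by applying (\ref{lin}) at levels $v-1$ and $v$ to the two test states of level $v$, which have $\pm\Phi''/\Phi'\asymp1/S_v$. Otherwise it follows from the first two bounds in (\ref{lin}), since $g'\le1$ and $|g''|\le C/d$. By (\ref{moments}),
\begin{equation}\label{inner}
\int d\nu\;\E\left[p_v\left(|\hat m_v|+|\hat\mu_v|/S_v\right)\right]\le Ch^{-a}(he^{-v})^{9/4}.
\end{equation}
In the same way, using $|m|\le Ch^{1/2-a}$ and (\ref{mono}) when $d_{v_1}<C\rho_{v_1}$,
\begin{equation}\label{last}
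\int d\nu\;\E\left|\overline Y\,(\Phi_{v_0}'m-F_{v_1})\right|\le Ch^{9/4-a}.
\end{equation}

\emph{Step 4: cancellation.} For any $\theta\ne\phi_v$ put
$$V_v(\theta)=\int_\C\E\left[\overline Y(\beta,y)\Psi_v(\theta)\mid\beta_v\right]dy .$$
We use $S$, $p$ and $d$ for this $\theta$ as we did for $\theta_v$. We claim that
\begin{equation}\label{outer}
|V_v|+S|V_v'|\le Ce^{17v/8}.
\end{equation}
Since $p_{v,v_1}^2\le Ce^{3v/4}p_{v,v_1}^{1/2}$, the Cauchy-Schwarz inequality and (\ref{moments}) give
\begin{equation}\label{abs}
\E\left[p_{v,v_1}^2(1+S_v/d_v)\mid\beta_v\right]\le Ce^{9v/8}.
\end{equation}
The rest of $\beta$ is the image under $G_v$ of an $\SLE_2$ outside the unit disc. Define $V_v^0(\theta,\phi_v)$ like $V_v$, but with $G_v$ replaced by $w\mapsto e^vw$, and with $\beta_v$ replaced by a radial segment inside $\overline Y$. This moves the curve by $O(e^v)$, uniformly. It also moves the pole of the Green's function by $O(e^v)$, which by Harnack's inequality changes that function by a relative amount $O(e^v)$ near $\theta$. Hence (\ref{mono}) and (\ref{abs}) show that $V_v-V_v^0$ satisfies (\ref{outer}). The symmetries of $\overline Y$ imply that $V_v^0\in\mathcal X$.

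By the Markov property, $V_v(\theta_v)=\E[p_{v,v+1}^2V_{v+1}(\theta_{v+1})\mid\beta_v]$. Therefore
$$V_v^0=TV_{v+1}^0+O(e^{17v/8}).$$
Since $17/8<5/2$, Lemma \ref{gap} gives $\|V_v^0\|_\infty\le Ce^{17v/8}$. To bound $V_v'$, differentiate the Markov identity. The term $TV^0_{v+1}$ is controlled by Lemma \ref{gap}. The other term is at most $Ce^{17v/8}\E[S_{v+1}^{-1}+d_v^{-1}]\le Ce^{17v/8}/S_v$. This proves (\ref{outer}).

Combining (\ref{inner}), (\ref{last}) and (\ref{outer}), we obtain
$$|I(h)|\le o(1)+Ch^{-2-a}\sum_v(he^{-v})^{9/4}e^{17v/8}\le o(1)+Ch^{1/8-a},$$
which is (\ref{goal}).
\end{proof}

\section{The growth exponent}\label{growthsec}

\subsection{Proof that the drift decays}

A \emph{disc rule} equals a constant $b$ on a disc and $1$ outside it. We use these rules because they depend continuously on $b$, uniformly over all blocks.

\begin{thm}\label{drift}
There exist $\eta>0$ and $M<\infty$ such that for every $\eta$-regular disc rule, every block of size $r\ge1$ and every $\tau\le\tau_B$,
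\begin{equation}\label{decay}
|m(s,\tau)|\le M\rho r^{-a}.
\end{equation}
\end{thm}

\begin{proof}
Suppose not. Then there are $\eta_n$-regular disc rules with $\eta_n\to0$, and numbers $\delta_n>0$, such that the finite quantities
$$M_n=\sup\frac{|m(s,\tau)|}{\rho(r^{-a}+\delta_n)}$$
tend to infinity. Choose blocks and stopping times that achieve half the supremum. Since $|m|\le C\rho$, their sizes $r_n$ tend to infinity. Put $\epsilon_n=M_n(r_n^{-a}+\delta_n)$.

We first replace these by blocks in bounded states, with radius bounded below. By additivity, some $\ell$-child has drift at least $c\ell^2\rho\epsilon_n$ in absolute value. Compare it with its two auxiliary states at depth $\rho$, whose values of $\alpha$ have opposite signs. By Proposition \ref{far}, its drift is a convex combination of the two numbers $m(s^\pm,\tau)/\Phi'(0)$, up to an error $C\ell^{3-2a}\rho\epsilon_n$. Fixing a small $\ell$, we obtain bounded states $s_n$ whose targets are at distance comparable to $r_n$ from the obstacle, and stopping times $\tau_n$ within one block, such that
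\begin{equation}\label{extremal}
|m(s_n,\tau_n)|\ge c\epsilon_n .
\end{equation}
Center the lattice at the target and scale it by $1/r_n$. Along a subsequence, $s_n$ converges, and the boundary of the disc converges to a set $\Gamma$ as in (L3). For a bounded state $s$, let $\chi_n(s,t)$ be $m(s,\tau)/\epsilon_n$, where $\tau$ is the first step at which the capacity reaches $t$. On compact sets of states and times, $\chi_n$ is bounded. Moreover, a stretch of capacity $t$ contributes $O(t^{1/2-a})+o(1)$ for small $t$.

We claim that if two sequences of bounded states have the same limit, then their values of $\chi_n$ differ by $o(1)$. Apply Theorem \ref{merge} with $\xi\to0$ slowly, and stop at a small radius $\lambda$. This changes $\chi_n$ by $O(\lambda^{1-2a})$. With probability tending to $1$, the stopped states have the same tip and the same limit, and their depth of agreement is bounded below in probability.

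Continue from these states, and stop if the depth falls below $d$. For small $d$ this is unlikely, and its effect on $\chi_n$ is at most a constant times its probability. Before then, $\Phi_t'(0)\to1$ and $\alpha_t\to0$. By Corollary \ref{transfer}, the total variation distance between the two continuations tends to $0$. Cut the common path into blocks of radius $\ell$ in the first state, and use the same stopping times in the second. By Proposition \ref{far}, the two normalized drifts differ by $O(\ell^{3-2a}/d^2)+o(1)$ on each block. There are $O(\ell^{-2})$ blocks on average. Letting $\ell$, $d$ and $\lambda$ tend to $0$, in this order, proves the claim.

Thus $\chi_n$ converges locally uniformly along a subsequence to a continuous function $\chi$. The walks converge to $\SLE_2$, so $\chi$ is a drift. If discrete stopping times converge jointly with the driving functions, their normalized drifts converge to $m(\sigma,\tau)$. Every bounded continuum stopping time is such a limit.

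We check that $\chi$ is local. Property (L1) follows from the definition of $M_n$. Slit states that agree have a common terminal arc, which we approximate by the same lattice path in both. Proposition \ref{far} then gives (L2). For (L3), cut the curve into blocks so small that their sets $U(C\rho)$ lie near $\Delta$. On these sets and on their images the rule has one constant value, so the identity holds on the lattice for lattice translations. It passes to the limit and adds up over the blocks.

By Theorem \ref{liouville}, $\chi=0$. But for a fixed $t$ that exceeds the capacity of any block,
$$m(s_n,\tau_n)/\epsilon_n=\chi_n(s_n,t)-\E\chi_n((s_n)_{\tau_n},t-t_{\tau_n})\longrightarrow0 ,$$
which contradicts (\ref{extremal}).
\end{proof}

\subsection{Proof that the Laplacian-$b$ walk is regular}

For a block of large size, put $\kappa(B)=\E[W_{\tau_B}^2]/w(B)$. Suppose that the rule is regular and satisfies (\ref{decay}). Expand $W_{\tau_B}^2$ over the $\ell$-children, with $\ell=\ell(B)\ge r^{-a/4}$. Completing the last child costs $O(\ell\rho^2)$. The children have size at least $cr^{1/2}$, so the cross terms cost $O(\rho^2r^{-a/2}/\ell)=O(\ell\rho^2)$. Hence $\kappa(B)=\E\kappa(B_1)+O(\ell(B))$, and Lemma \ref{chain} gives
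\begin{equation}\label{average}
|\kappa(B)-\E\kappa(B_I)|\le CK^{-a/4}.
\end{equation}

\begin{prop}\label{bootstrap}
For every small $\eta>0$ there exists $\eps>0$ such that, if $|b-1|<\eps$, the constant rule $b$ is $\eta$-regular and satisfies (\ref{decay}).
\end{prop}

\begin{proof}
Fix a disc, and let $\eta(b)\ge0$ be the least value for which the disc rule satisfies (\ref{regular}). Then $\eta(1)=0$. The walk takes a bounded number of steps in the disc, so $\eta(b)$ is continuous. We will show that $\eta(b)\le\eta$ implies $\eta(b)\le\eta/2$ when $|b-1|<\eps$, where $\eps\le\eta$ does not depend on the disc.

Choose $K$ and $R$ so that $K^{-a/4}\le c\eta$ and $\varpi(R)\le c\eta$, with $c$ small. By Lemma \ref{small} and Theorem \ref{lsw}, if $\eps$ is small then (\ref{regular}) holds with $c\eta$ for all sizes up to $KR$. In particular, $|\kappa(B)-2|\le Cc\eta$ for sizes in $[R,KR]$. For larger sizes, Theorem \ref{drift} and (\ref{average}) give (\ref{regular}) with $\eta/2$.

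By continuity, $\eta(b)\le\eta/2$ for $|b-1|<\eps$. Each block lies in a bounded region, so we may let the disc increase to the whole plane.
\end{proof}

\subsection{Convergence to $\SLE_\kappa$}

From now on the rule is a constant $b$ close to $1$.

\begin{thm}\label{kappa}
There is a number $\kappa(b)$ such that $\kappa(B)\to\kappa(b)$ as the size of $B$ tends to infinity.
\end{thm}

\begin{proof}
Let $\kappa_-$ and $\kappa_+$ be the lower and upper limits, and suppose that $\kappa_-<\kappa_+$. By (\ref{decay}), every limit of rescaled driving functions, along blocks of diverging size, is a continuous martingale with $\kappa_-\le d\langle W\rangle/dt\le\kappa_+$.

Take blocks $B_n$ of sizes $r_n\to\infty$ with $\kappa(B_n)\to\kappa_+$. Up to the end of the block, their limit is Brownian motion of variance $\kappa_+$. Fix a large $K$ and a small $\lambda$. Applying (\ref{average}) to much larger blocks, we find blocks $\wt B_n$ with sizes in $[\lambda r_n,K\lambda r_n]$ and
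\begin{equation}\label{low}
\kappa(\wt B_n)\le\kappa_-+CK^{-a/4}+o(1).
\end{equation}
Using (\ref{average}), we can arrange that the radii in both sequences tend to $0$. By Lemma \ref{girsanov} we may then pass to auxiliary states, so we assume that all the states are bounded. We also assume that the rescaled charts converge.

Let $\zeta$ be given by Theorem \ref{merge} for a small absolute $\xi$, and let $L$ be large. If $\lambda$ is small, a translate of the region $\wt f(\{|z|<L\wt\rho,\ \Im z>\wt\rho/L\})$ fits well inside $U(s_n,c\rho)$. Consider a simple curve that runs along the boundary of this region, leaves an opening at the top, and then returns along the inside to the middle of the bottom side. It creates a block that is $\zeta/2$-close to the translate of $\wt B_n$. Brownian motion follows the driving function of this curve with positive probability. So with probability bounded below, the walk from $B_n$ reaches a block $B_n^*$ that is $\zeta$-close to a translate of $\wt B_n$. We can choose realizations of $B_n^*$ whose limit again has variance $\kappa_+$.

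By Theorem \ref{merge}, with probability at least $1/2$ the walks from $\wt B_n$ and $B_n^*$ reach states that agree to depth $d\wt\rho$, where $d$ is absolute. By Lemma \ref{girsanov} and (\ref{change}), the limit from $\wt B_n$ then has $d\langle W\rangle=\kappa_+dt$ throughout a block of radius $cd\wt\rho$. Hence
$$\liminf\kappa(\wt B_n)\ge\kappa_-+c(\kappa_+-\kappa_-),$$
with $c$ independent of $K$. For large $K$ this contradicts (\ref{low}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
By (\ref{decay}), Theorem \ref{kappa} and the martingale central limit theorem, $\rho^{-1}W_{\rho^2t}$ converges to Brownian motion of variance $\kappa(b)$ on bounded time intervals, uniformly as the size of the block tends to infinity. Taking $\rho=\rho_0$ gives the radial statement. It also shows that the increments of the whole-plane driving function converge on every interval of capacity times $[\log n-T,\log n+T]$. Since $T$ is arbitrary, the limiting angle is uniform, and the limit is the driving function of whole-plane $\SLE_{\kappa(b)}$. Proposition \ref{bootstrap} shows that $\kappa(b)\to2$ as $b\to1$.
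\end{proof}

\subsection{Deriving the growth exponent from the scaling limit}

Let $o=\infty$. Let $z=f(\zeta)$ be a vertex with $\Im\zeta\le C_0$. By Koebe's theorem, $|f'(\zeta)|\Upsilon_t(\zeta)$ is comparable to the distance from $z$ to the current obstacle. Put
$$J=\Im\zeta/|\sin(\Re\zeta/2)| .$$
Convergence of the driving function covers only bounded times, so we need a separate bound on later returns to $z$.

\begin{lemma}\label{return}
If $\dist(z,A)$ is large, the probability that $\Upsilon_t(\zeta)$ is ever halved is at most $CJ^c$.
\end{lemma}

\begin{proof}
We may assume that $J$ is small. We divide the path into stages, for as long as $J$ stays below a small constant. Let $x=|\Re\zeta|$ at the start of a stage.

If $(s,cx)$ has size at least a large constant $r_0$, this block is the next stage. For $\SLE_2$, It\^o's formula shows that as $J\to0$ the drift of $\log J$ is at most $-1/(4\sin^2(x/2))$. So if $\eta$ is small, the increment of $\log J$ is bounded and has mean at most $-c$.

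Otherwise $x$ is tiny, because the obstacle is large. Apply Lemma \ref{small} with $\rho=x$, $\ell=1/100$ and $L=2$. By Harnack's inequality, live vertices joined to $X_\sigma$ within distance $R$ have height at least $c(R)x$ in the chart. We can thus fix $\lambda$ so that LERW from $s_\sigma$ ever meets the half-disc of radius $x/\lambda$ about $\Re\zeta$ with probability at most $1/10$. Now take $L\gg\lambda$, and end the stage when the walk meets this half-disc or leaves $U(Lx)$. If $\eps$ is small, Lemma \ref{small} shows that the first case has probability at most $1/5$. Up to constants, $J$ is the harmonic measure from $z$ of the boundary on the far side of the tip. Hence $J$ is multiplied by at most $C\lambda$ in the first case and by at most $C/L$ in the second.

In both kinds of stage, a small power of $J$ satisfies $\E[J_{k+1}^c\mid\text{past}]\le(1-c')J_k^c$, and $\log\Upsilon$ decreases by at most $CJ_k^2$. So, outside an event of probability $CJ^c$, the sequence $J_k$ stays small and $\sum_kJ_k^2$ is small.
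\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
Put $\beta=1-\kappa(b)/8$ and fix a large $K$. We first prove the upper bound. There is $r_1=r_1(K)$ such that, from any state with $\Im\zeta\le C_0$ and $\dist(z,A)\ge r_1$,
\begin{equation}\label{step}
\mathbf P\{\Upsilon\text{ ever decreases by a factor }e^{-K}\}\le Ce^{-\beta K},
\end{equation}
where $C$ does not depend on $K$. If $J\le J_0(K)$, this follows from Lemma \ref{return}. Otherwise $(s,c|\zeta|)$ has large size, and we use the convergence of the driving function on a time interval $[0,T|\zeta|^2]$. For SLE, $J\to0$ almost surely. So for $T=T(K)$ large, $J<J_0$ at the end of this interval, outside an event of probability $e^{-K}$. Theorem \ref{onepoint} and Lemma \ref{return} now give (\ref{step}).

Start when the logarithmic capacity of the path first exceeds $|z|/10$, and iterate (\ref{step}). One step changes $\Upsilon$ by a bounded factor. As $K$ is arbitrary, $X$ visits $z$ with probability at most $|z|^{-\beta+o(1)}$. Summing over the ball gives $\Gr_b(n)\le n^{2-\beta+o(1)}$.

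For the lower bound, start when the logarithmic capacity first exceeds $\delta n$, and let $10\delta n\le|z|\le20\delta n$. Then $\Im\zeta\asymp1$. By part 3 of Theorem \ref{onepoint} and the convergence of the driving function, with probability at least $ce^{-\beta K}$ the walk decreases $\Upsilon$ by a factor $e^{-K}$ within time $C(\Im\zeta)^2$, and ends with $|\Re\zeta|<2\Im\zeta$. We iterate until $\dist(z,A)\le r_1(K)$. By Loewner's equation, $\Im\zeta$ decreases geometrically along these iterations. The total time is therefore bounded by a constant that does not depend on $K$. If $\delta$ is small, the path stays in the ball of radius $n$.

Thus $X$ comes within $r_1$ of $z$ before leaving the ball with probability at least $c(K)n^{-\beta-C/K}$. Each vertex of the path accounts for $O(r_1^2)$ such points $z$. Hence $\Gr_b(n)\ge c(K)n^{2-\beta-C/K}$. Since $K$ is arbitrary and $2-\beta=1+\kappa(b)/8$, the theorem follows.
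\end{proof}

\end{document}
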